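\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumitem}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Af}{\mathbb A}
\newcommand{\clO}{\mathcal O}
\newcommand{\tY}{\widetilde Y}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\wdt}{w}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\subs}[2]{\par\medskip\noindent #1) \textit{#2}\par\smallskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{constr}[thm]{Construction}
\newtheorem{remark}[thm]{Remark}

\title[The Diophantine sets of the real polynomial ring]
{The Diophantine sets of the real polynomial ring\\[4pt]
{\scriptsize with applications to existential rank and to the degree problem}}
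\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Diophantine subsets of $\RR[t]^n$. They are the sets which are
stable under small deformations along varieties of bounded dimension, defined over
a field of finite transcendence degree. We also give an infinitesimal obstruction
to being Diophantine, valid in $k[t]$ for every large field $k$ of characteristic
zero. Among the consequences are: (i)~a classification of the Diophantine linear
subspaces and linear operators over $\RR[t]$; (ii)~differentiation and composition
are not Diophantine in $\RR[t]$, $\CC[t]$ or $\QQ_p[t]$, and these rings have no
universal Diophantine equation; (iii)~equality of degrees has no finite-fold
Diophantine definition in $\CC[t]$, which answers a question of Scanlon in part.
\end{abstract}

\maketitle

\section{Introduction}

We begin by fixing notation. For a field $k$ we write $A:=k[t]$, and $A_d\subset A$
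is the space of polynomials of degree $\le d$, which we also regard as an affine
space over $k$. A set $D\subseteq A^n$ is \textsf{Diophantine} if
\[
D=\{\,a\in A^n\mid \exists\, y\in A^e:\ P_1(a,y)=\dots=P_s(a,y)=0\,\}
\leqno{(*)}
\]
for some polynomials $P_j$ with coefficients in $A$. We call $y$ a \textsf{witness}
for $a$, and we say that $(*)$ is a definition \textsf{over} a subfield
$k_0\subseteq k$ if the $P_j$ have coefficients in $k_0[t]$. The least possible
number $e$ of unknowns is the (positive) \textsf{existential rank} $\rk(D)$.

\smallskip\noindent
\textbf{Hypothesis.} All fields have characteristic zero.
\smallskip

This paper is about the problem of describing all the Diophantine sets of a
polynomial ring. The model is the theorem of
\textsc{Davis}--\textsc{Putnam}--\textsc{Robinson}~\cite{DPR} and
\textsc{Matiyasevich}~\cite{Ma}, by which the Diophantine sets over $\ZZ$ are the
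recursively enumerable ones. The same description holds over $\ZZ[t]$ by
\textsc{Denef}~\cite{De2}, and over the polynomial ring of a finite field or a
number field by \textsc{Demeyer}~\cite{Dm1}, \cite{Dm2}.

For the uncountable rings $\RR[t]$ and $\CC[t]$ much less is known.
\textsc{Denef}~\cite{De1} showed that $\ZZ$ is Diophantine in both.
\textsc{Garcia-Fritz}--\textsc{Pasten}--\textsc{Pheidas}~\cite{GPP} took up the
classification problem, which they regarded as out of reach beyond the known cases,
and proved a necessary condition: each $D\cap A_d$ is a countable union of sets which
are Diophantine over $k$. This condition looks at one degree at a time, so it says
nothing about sets such as $k[t^2]$ or the graph of $d/dt$. For the \emph{field}
$k(t)$, with $k$ uncountable and large, \textsc{Koll\'ar}~\cite{Ko2} found strong
restrictions on Diophantine sets, and \textsc{Pasten}~\cite{Pa} deduced that the
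existential rank is unbounded over $\CC(t)$; see also
\textsc{Daans}--\textsc{Dittmann}--\textsc{Fehm}~\cite{DDF}. Koll\'ar's theorem
produces solutions with new poles, and therefore does not apply to $k[t]$.

Our main result solves the classification problem for $\RR[t]$. Let
$z=(z_1,\dots,z_N)\in\RR[t]^N$ and let $k_0\subseteq\RR$ be a subfield. A
\textsf{specialization} of $z$ over $k_0$ is a tuple $z'\in\RR[t]^N$ which satisfies
every polynomial equation with coefficients in $k_0[t]$ that $z$ satisfies. A
property holds for the specializations \textsf{near} $z$ if it holds for those in
some neighborhood of $z$ in the finite dimensional real vector space
$\prod_iA_{d_i}$, where $d_i:=\max(\deg z_i,0)$.

\begin{thm}\label{main}
For a subset $D\subseteq\RR[t]^n$ the following are equivalent:
\begin{itemize}[leftmargin=30pt]
\item[{\rm i)}] $D$ is Diophantine.
\item[{\rm ii)}] There are a subfield $k_0\subset\RR$ with $\td(k_0|\QQ)<\infty$ and
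an integer $\rho\ge0$ such that every $a\in D$ extends to a tuple $z=(a,b)$ of
polynomials, of any length, with
\[
\td\big(k_0(t,z)\,|\,k_0(t)\big)\le\rho
\]
and with $a'\in D$ for all specializations $(a',b')$ of $z$ over $k_0$ near $z$.
\item[{\rm iii)}] There are a subfield $k_0\subset\RR$ with $\td(k_0|\QQ)<\infty$
and an integer $e$ such that $D$ is a union of sets, each of which has a Diophantine
definition over $k_0$ with $e$ unknowns.
\end{itemize}
\end{thm}

No recursiveness is required in ii) or iii), and the degrees of the polynomials and
of the equations are not bounded. What takes the place of recursive enumerability is
the bound on the dimension $\rho$. The next result shows how this bound can be read
off from $D$ itself. We define the \textsf{width} of a $k$-subspace
$\Lambda\subseteq A^n$ by
\[
\wdt(\Lambda):=\dim_k\,(\Lambda+t\Lambda)/\Lambda .
\]
Recall from \textsc{Pop}~\cite{Po} that $k$ is \textsf{large} if every integral
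$k$-variety with a smooth $k$-point has a Zariski dense set of $k$-points. The
\textsf{$k_0$-locus} of $a\in A_d^n$ is the smallest closed subvariety of $A_d^n$
which is defined over $k_0$ and contains $a$.

\begin{thm}\label{width}
Let $k$ be large, and let $k_0$ be a relatively algebraically closed subfield. Let
$D\subsetneq A^n$ have a Diophantine definition over $k_0$ with $e$ unknowns. Then
the $k_0$-locus of any $a\in D\cap A_d^n$ lies in a closed geometrically integral
$k$-subvariety $Z\subseteq A_d^n$ such that:
\begin{itemize}[leftmargin=30pt]
\item[{\rm 1)}] $D\cap Z(k)$ is Zariski dense in $Z$.
\item[{\rm 2)}] At a general point of $Z(\bar k)$, the tangent space of $Z$, viewed
as a subspace of $\bar k[t]^n$, has width at most $n+e-1$.
\end{itemize}
\end{thm}

For linear sets the two theorems match, and give an explicit criterion. The following
applies in particular to $k=\RR$, $\CC$ and $\QQ_p$.

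\begin{thm}\label{appl}
Let $k$ be a large field with $\td(k|\QQ)=\infty$. Then one has:
\begin{itemize}[leftmargin=30pt]
\item[{\rm 1)}] A Diophantine $k$-subspace $\Lambda\subseteq A^n$ satisfies
$\wdt(\Lambda)\le n+\rk(\Lambda)-1$. For $k=\RR$, a subspace is Diophantine if and
only if it has finite width and is spanned by vectors with coefficients in one
subfield of finite transcendence degree.
\item[{\rm 2)}] If a $k$-linear map $\theta:A\to A$ has Diophantine graph, then
$t\theta-\theta t$ has finite rank. For $k=\RR$, the graph is Diophantine if and only
if this holds and the coefficients of all the $\theta(t^j)$ generate a field of
finite transcendence degree.
\item[{\rm 3)}] The maps $f\mapsto df/dt$ and $f\mapsto f\circ h$, for nonconstant
$h\neq t$, are not Diophantine. The Diophantine $k$-subalgebras of $A$ are $k$ and
those of finite codimension.
\item[{\rm 4)}] For every $m\ge1$ the set
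\[
D_m:=\{\,x_0^{m+1}+t\,x_1^{m+1}+\dots+t^{m-1}x_{m-1}^{m+1}\mid x_i\in A\,\}
\]
has existential rank exactly $m$. Hence there is no Diophantine subset of any
$A\times A^r$ whose fibers over $A^r$ include all the Diophantine subsets of $A$.
\item[{\rm 5)}] For $k=\RR$, a subset of $A_d^n$ is Diophantine if and only if it is
a union of semialgebraic sets defined over one subfield of finite transcendence
degree.
\end{itemize}
\end{thm}

For example, the map which sends $f\in\RR[t]$ to the polynomial part of the Laurent
series $\exp(1/t)f$ is Diophantine, whereas $f(t)\mapsto f(t+1)$ is not. The graph of
the latter is decidable in the sense of
\textsc{Blum}--\textsc{Shub}--\textsc{Smale}~\cite{BSS}. So the description by
recursive enumerability does not carry over to $\RR[t]$ or $\CC[t]$ even when
computation over the field of constants is allowed. The hypothesis on $\td(k|\QQ)$
cannot be dropped, see Remark~\ref{sharp}.

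The proof of Theorem~\ref{main} uses that degrees can be compared in a Diophantine way
in $\RR[t]$. \textsc{Scanlon} asked whether the relation $\deg f=\deg g$ is
Diophantine in $\CC[t]$, see \cite{GPP}, Problem~1.1. We do not settle this question.
We prove that any such definition must have very large sets of witnesses.

\begin{thm}\label{degree}
Suppose given a Diophantine definition of $\deg f=\deg g$ over $\CC[t]$. Then for
every $r$ there is a pair $(f,g)$ whose witnesses contain an algebraic family of
dimension $\ge r$. In particular, there is no definition in which every pair has only
finitely or countably many witnesses.
\end{thm}

\section{Proof of Theorem~\ref{main}}

In this section $k=\RR$.

\subs{A}{Plan of the proof}

The implication i) $\Rightarrow$ ii) is immediate: take for $k_0$ the field generated
by the real numbers occurring in $(*)$, for $b$ a witness for $a$, and $\rho=n+e$.
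The rest is done in three steps.
\begin{itemize}[leftmargin=52pt]
\item[Step 1.] A polynomial in a fixed number of variables can be evaluated on $A$ in
a Diophantine way, uniformly in its code. This is Lemma~\ref{eval} in Subsection~B).
\item[Step 2.] One real parameter selects an arbitrary set of codes, which gives
iii) $\Rightarrow$ i). This is Proposition~\ref{union} in Subsection~C).
\item[Step 3.] The local data in ii) can be expressed with $\rho+7$ unknowns, which
gives ii) $\Rightarrow$ iii). This is Proposition~\ref{compress} in Subsection~D).
\end{itemize}

Diophantine sets are closed under finite unions, finite intersections and projections.
Finitely many equations over $A$ are equivalent to one, the vanishing of the sum of
their squares. We also need the following.

\begin{fact}\label{basic}\leavevmode
\begin{itemize}[leftmargin=30pt]
\item[a)] $\RR\subset A$ is Diophantine, since it consists of $0$ and the units. So
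are the relations $\le$ and $<$ on $\RR$.
\item[b)] A real polynomial is nonnegative on $\RR$ if and only if it is a sum of two
squares in $A$. Hence for nonconstant $g$, one has $\deg f\le\deg g$ if and only if
$c\,(1+g^2)-f^2$ is a sum of two squares for some $c\in\RR$. This use of positivity
goes back to \textsc{Denef}~\cite{De1}.
\item[c)] $\QQ[t]$ is Diophantine in $\RR[t]$, and every recursively enumerable subset
of $\QQ[t]^m$ is Diophantine over $\QQ[t]$, hence over $\RR[t]$. This is due to
\textsc{Demeyer}~\cite{Dm2}, building on \textsc{Denef}~\cite{De2}; see \cite{GPP},
Section~2.
\end{itemize}
\end{fact}

\subs{B}{Evaluation by Kronecker substitution}

Fix $m$, and an effective numbering $c\mapsto F_c$ of $\ZZ[T,X_1,\dots,X_m]$.

\begin{lem}\label{eval}
The set $\{(c,x,F_c(t,x))\mid c\in\NN,\ x\in A^m\}\subset A^{m+2}$ is Diophantine.
\end{lem}

\begin{proof}
Given $c$ and an integer $M_0\ge1$, let $\delta:=\max(\deg F_c,1)$, where $\deg$ is
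the total degree, and set
\[
M_i:=\delta M_{i-1}+1\quad(1\le i\le m),\qquad g_m:=F_c(t,t^{M_1},\dots,t^{M_m}).
\]
The tuples $(c,t^{M_0},\dots,t^{M_m},g_m)$ obtained in this way form a recursively
enumerable, hence Diophantine, set $\Sigma$.

Let $x\in A^m$ satisfy $\deg x_i\le M_0$ for all $i$, and put
\[
g_i:=F_c(t,t^{M_1},\dots,t^{M_i},x_{i+1},\dots,x_m),\qquad 0\le i\le m .
\]
Then $g_0=F_c(t,x)$. For $1\le i\le m$ one has $\deg g_{i-1}\le\delta M_{i-1}$, and so
\[
g_{i-1}\equiv g_i \pmod{t^{M_i}-x_i},\qquad \deg(t\,g_{i-1})\le\deg t^{M_i}.
\leqno{(\dag)}
\]
Since $t^{M_i}-x_i$ has degree $M_i$, these conditions say that $g_{i-1}$ is the
remainder of $g_i$ on division by $t^{M_i}-x_i$. In particular they determine
$g_{m-1},\dots,g_0$ from $g_m$.

Therefore $f=F_c(t,x)$ if and only if there are a tuple
$(c,t^{M_0},\dots,t^{M_m},g_m)\in\Sigma$ and elements $g_{m-1},\dots,g_0\in A$ such
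that $\deg x_i\le\deg t^{M_0}$ and $(\dag)$ hold for all $i$, and $g_0=f$. By
Fact~\ref{basic} this condition is Diophantine.
\end{proof}

\subs{C}{Unions with a bounded number of unknowns}

The next lemma is the familiar device of storing an oracle in a real constant, as in
the theory of computation over $\RR$ of \cite{BSS}.

\begin{lem}\label{oracle}
Every subset $S\subseteq\NN$ is Diophantine in $A$.
\end{lem}

\begin{proof}
Let $\omega:=\sum_{j\in S}4^{-j-1}$. The integer part of $4^{c+1}\omega$ is
$\sum_{j\in S,\,j\le c}4^{c-j}$, which is odd exactly when $c\in S$. So $c\in S$ if
and only if $2l+1\le4^{c+1}\omega<2l+2$ for some $l\in\NN$. Now apply
Fact~\ref{basic},~a) and~c).
\end{proof}

\begin{prop}\label{union}
Let $k_0\subset\RR$ have finite transcendence degree, and let $\mathcal S$ be any
subset of $k_0[T,X_1,\dots,X_N]$. Then the set
$\bigcup_{P\in\mathcal S}\{x\in A^N\mid P(t,x)=0\}$ is Diophantine.
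\end{prop}

\begin{proof}
Fix a transcendence basis $\xi=(\xi_1,\dots,\xi_r)$ of $k_0|\QQ$. Let
$P\in\mathcal S$. Its coefficients lie in $\QQ(\xi,\alpha)$ for some $\alpha\in k_0$.
After multiplying $P$ by a nonzero constant, we can write $P=F(T,X,\xi,\alpha)$, where
$F$ has integer coefficients. Choose $G$ with integer coefficients such that
$G(\xi,U)$ is a nonzero polynomial in $U$ vanishing at $\alpha$. Choose
$Q\in\ZZ[U]$ which is positive at $\alpha$ and negative at the other real roots of
$G(\xi,U)$. For $u\in A$, the equations $G(\xi,u)=0$ and $Q(u)v^2=1$ can be solved
with $v\in A$ if and only if $u=\alpha$. Hence $P(t,x)=0$ if and only if
\[
F(t,x,\xi,u)^2+G(\xi,u)^2+\big(Q(u)v^2-1\big)^2=0\quad\text{for some }u,v\in A .
\]
The left side is $F_{c(P)}(t,x,\xi,u,v)$ for some code $c(P)$, with $m=N+r+2$
independent of $P$. Put $S:=\{c(P)\mid P\in\mathcal S\}$. Then our set is defined by
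\[
\exists\,c,u,v:\quad c\in S,\quad F_c(t,x,\xi,u,v)=0,
\]
and it is Diophantine by Lemmas~\ref{eval} and~\ref{oracle}.
\end{proof}

\subs{D}{From dimension to number of unknowns}

\begin{prop}\label{compress}
Let $D$, $k_0$, $\rho$ be as in Theorem~\ref{main},~{\rm ii)}. Then every $a\in D$
lies in a subset $D_a\subseteq D$ which has a Diophantine definition over $k_0$ with
$\rho+7$ unknowns.
\end{prop}

\begin{proof}
Let $z=(a,b)$ be as in ii), let $d_i:=\max(\deg z_i,0)$, and $d:=\max_i d_i$. We first
describe a neighborhood of $z$ by one inequality. For a tuple $w$ of polynomials put
\[
\|w\|^2:=\sup_{x\in\RR}\ \sum_i\frac{w_i(x)^2}{(1+x^2)^{d_i}} .
\]
This is finite exactly on $\prod_iA_{d_i}$, and $\|\cdot\|$ is a norm there. Choose
$z^0\in\prod_iA_{d_i}$ with rational coefficients, and a rational $\varepsilon>0$,
such that $\|z-z^0\|\le\varepsilon$ and such that $a'\in D$ for every specialization
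$z'=(a',b')$ with $\|z'-z^0\|\le\vareps$. Set
\[
H(t,z'):=\varepsilon^2(1+t^2)^d-\sum_i(1+t^2)^{d-d_i}(z'_i-z^0_i)^2 .
\]
For any tuple $z'$ of polynomials, $\|z'-z^0\|\le\varepsilon$ if and only if $H(t,z')$
is a sum of two squares. Let $h:=H(t,z)$.

Next consider $B:=k_0[t,z]\subset A$. This is a finitely generated $k_0$-domain of
dimension at most $\rho+1$. By Noether normalization and the primitive element
theorem, there is a tuple $y\in B^{\rho+2}$ such that $B$ is integral over
$B_0:=k_0[t,y]$ and $\Frac B=\Frac B_0$. Choose $q\in k_0[T,Y]$ with $q(t,y)\ne0$ and
$B\subseteq B_0[1/q(t,y)]$, and choose $\lambda\in\QQ$ which is not a root of
$q(t,y)\in A$.

Let $D_a$ be the set of all $a'\in A^n$ for which there exist $y'\in A^{\rho+2}$ and
$h',u_1,u_2,u_3,u_4\in A$ satisfying:
\begin{itemize}[leftmargin=30pt]
\item[a)] $(a',y',h')$ is a specialization of $(a,y,h)$ over $k_0$.
\item[b)] $u_1\,q(t,y')+u_2\,(t-\lambda)=1$.
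\item[c)] $h'=u_3^2+u_4^2$.
\end{itemize}
By the Hilbert basis theorem, a) amounts to finitely many equations. So this is a
Diophantine definition over $k_0$ with $\rho+7$ unknowns. Clearly $a\in D_a$.

Now let $a'\in D_a$. Condition a) gives a homomorphism of $k_0[t]$-algebras
$k_0[t,a,y,h]\to A$. By b) it does not kill $q(t,y)$, so it extends to a homomorphism
$\varphi:B_0[1/q(t,y)]\to\RR(t)$. The elements of $\varphi(B)$ are integral over
$\varphi(B_0)\subseteq A$, and $A$ is integrally closed. Hence
$\varphi(B)\subseteq A$. Thus $z':=\varphi(z)$ is a specialization of $z$ of the form
$(a',b')$. By c), $H(t,z')=h'$ is a sum of two squares, so
$\|z'-z^0\|\le\varepsilon$. Therefore $a'\in D$.
\end{proof}

\subs{E}{End of the proof of Theorem~\ref{main}}

If ii) holds, then $D=\bigcup_aD_a$ by Proposition~\ref{compress}, so iii) holds. If
iii) holds, write each member of the union by means of a single equation over $k_0[t]$
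in $N=n+e$ variables. Then $D$ is a projection of a set as in
Proposition~\ref{union}, so i) holds. \qed

\section{Proof of Theorem~\ref{width}}

\subs{A}{The variety swept out by a family of solutions}

Following \textsc{Koll\'ar}~\cite{Ko2}, we view solutions as sections of a fibration
and pass to the variety which a family of sections sweeps out. We do this inside a
vector bundle, so that all deformations are again polynomial solutions of bounded
degree.

\begin{constr}\label{sweep}
Let $\mathbb E\to\PP^1$ be the total space of $\bigoplus_{i=1}^N\clO(d_i)$. Its space
of sections is $\prod_iA_{d_i}$, and over the affine $t$-line it is
$\Af^1\times\Af^N$. Let $M\subseteq\prod_iA_{d_i}$ be a geometrically integral closed
$k$-subvariety.
\begin{itemize}[leftmargin=25pt]
\item[1)] Let $Y\subseteq\mathbb E$ be the closure of the image of the evaluation map
$M\times\PP^1\to\mathbb E$. It is geometrically integral. An equation over $A$ which
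holds at all points of $M$ holds on $Y$ over $\Af^1$, and hence for all sections
of~$Y$.
\item[2)] Let $\tY\to Y$ be a projective resolution of singularities. The generic
member $\PP^1_{k(M)}\to Y$ of our family is dominant, so it lifts to $\tY$ by the
valuative criterion of properness. Thus there is a dense smooth open
$M^\circ\subseteq M$ with a dominant $\PP^1$-morphism $M^\circ\times\PP^1\to\tY$
lifting the evaluation map.
\item[3)] The morphism $\tY\to\PP^1$ is smooth along every section $\sigma$, because
$\tY$ is smooth. So $E_\sigma:=\sigma^*T_{\tY/\PP^1}$ is a vector bundle of rank
$\dim Y-1$. We call $\sigma$ \textsf{free} if $E_\sigma\cong\bigoplus_i\clO(l_i)$
with all $l_i\ge0$. This is an open condition, and it implies $H^1(\PP^1,E_\sigma)=0$.
\item[4)] For general $(z,x)\in M^\circ\times\PP^1$, let $\sigma$ be the lift of $z$.
By generic smoothness, $T_zM$ maps onto the fiber of $E_\sigma$ at $x$. This map
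factors through $H^0(\PP^1,E_\sigma)$, so $\sigma$ is free. After shrinking
$M^\circ$, we suppose that all its members have free lifts.
\end{itemize}
\end{constr}

\begin{fact}[\cite{Ko1}, I.1 and I.2]\label{hilb}
The sections of $\tY\to\PP^1$ are parametrized by an open subscheme of a Hilbert
scheme. Its tangent space at $\sigma$ is $H^0(\PP^1,E_\sigma)$, and it is smooth at
$\sigma$ if $H^1(\PP^1,E_\sigma)=0$.
\end{fact}

\subs{B}{End of the proof of Theorem~\ref{width}}

Let $y\in A_{d'}^e$ be a witness for $a$. Let $M\subseteq A_d^n\times A_{d'}^e$ be the
$k_0$-locus of $z:=(a,y)$, viewed over $k$. Since $k|k_0$ is a regular extension, $M$
is geometrically integral. The point $z\in M(k)$ is generic over $k_0$, hence smooth.
As $k$ is large, $M(k)$ is dense in $M$.

Apply Construction~\ref{sweep}. The equations $P_j=0$ from $(*)$ hold on $M$, hence on
$Y$. One of the $P_j$ is nonzero because $D\ne A^n$. Therefore
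\[
\rho:=\dim Y-1\le n+e-1 .
\]
By Fact~\ref{hilb} the scheme of free sections of $\tY$ is smooth. Let $S$ be a
connected open subscheme of finite type which contains the image of $M^\circ$. It has
a $k$-point, so it is geometrically integral, and $S(k)$ is dense in $S$.

Composing sections with $\tY\to\mathbb E$ and taking the first $n$ coordinates gives
a morphism $\pi:S\to A_d^n$ with $\pi(S(k))\subseteq D$. Let $Z$ be the closure of its
image. Then $Z$ contains the projection of $M$, hence the $k_0$-locus of $a$, and
assertion~1) holds.

By generic smoothness, a general point of $Z(\bar k)$ is of the form $\pi(\sigma)$,
where the tangent space $T$ of $Z$ at $\pi(\sigma)$ is the image of
$d\pi:H^0(\PP^1,E_\sigma)\to\bar k[t]^n$. Now $d\pi$ is induced by a map of sheaves
\[
E_\sigma=\bigoplus_{i=1}^{\rho}\clO(l_i)\longrightarrow\clO(d)^n,\qquad l_i\ge0,
\]
and such a map is given by vectors $v_1,\dots,v_\rho\in\bar k[t]^n$. Hence $T$ is
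spanned by the $t^jv_i$ with $0\le j\le l_i$. So $T+tT$ is spanned by $T$ and the
$\rho$ vectors $t^{l_i+1}v_i$. This proves assertion~2). \qed

\section{Proof of Theorem~\ref{appl}}

\subs{A}{Subspaces of given width}

The following is a weak form of Kronecker's normal form for pencils of matrices.

\begin{lem}\label{kron}
Over any field $k$, a finite dimensional subspace $U\subset A^n$ of width $w$ can be
written as $U=\sum_{i=1}^wA_{l_i}v_i$, with $v_i\in A^n$ and $l_i\ge0$.
\end{lem}

\begin{proof}
We use induction on $\dim U$. Let $U\neq0$, so that $w\ge1$. The subspace
$U':=\{u\in U\mid tu\in U\}$ has codimension $w$ in $U$. Since $U'+tU'\subseteq U$, we
have $w':=\wdt(U')\le w$. By induction $U'=\sum_{i\le w'}A_{l_i}v_i$. Then
$U'+tU'=\sum_{i\le w'}A_{l_i+1}v_i$ has codimension $w-w'$ in $U$, and we add $w-w'$
summands of the form $A_0v$.
\end{proof}

\subs{B}{End of the proof of Theorem~\ref{appl}}

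To 1): Let $\Lambda\ne A^n$ be defined with $e$ unknowns, and put
$U:=\Lambda\cap A_d^n$. Choose a relatively algebraically closed $k_0\subset k$ of
finite transcendence degree over which the equations and a basis of $U$ are defined.
Let $a\in U$ have coordinates in this basis which are algebraically independent over
$k_0$. Then the $k_0$-locus of $a$ is $U$. The variety $Z$ of Theorem~\ref{width}
contains $U$ and has a dense set of points in $U$, so $Z=U$. Hence
$\wdt(U)\le n+e-1$. As $d$ grows, the images of the spaces $(U+tU)/U$ increase and
exhaust $(\Lambda+t\Lambda)/\Lambda$. Thus $\wdt(\Lambda)\le n+e-1$.

Now let $k=\RR$, and let $\Lambda$ have a Diophantine definition over a real closed
field $k_0\subset\RR$ of finite transcendence degree. Suppose that some
$a\in\Lambda\cap A_d^n$ is not in the span of $\Lambda\cap A_d^n\cap k_0[t]^n$. Then
some linear form on $A_d^n$, defined over $k_0$, vanishes on that span but not at $a$.
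The existence of such an $a$, with a witness of given degree, is an existential
statement about $\RR$ with parameters in $k_0$. By Tarski's theorem it holds in $k_0$,
which is absurd. So $\Lambda$ is spanned by $\Lambda\cap k_0[t]^n$.

Conversely, let $\Lambda$ have width $w<\infty$ and be spanned by vectors in
$k_0[t]^n$, with $\td(k_0|\QQ)<\infty$. We check condition ii) of
Theorem~\ref{main}. Let $a\in U:=\Lambda\cap A_d^n$. The kernel of
$(U+tU)/U\to(\Lambda+t\Lambda)/\Lambda$ lies in $(\Lambda\cap A_{d+1}^n)/U$, which has
dimension $\le n$. Hence $\wdt(U)\le w+n$. Since $U$ is defined over $k_0$,
Lemma~\ref{kron} over $k_0$ gives $U=\sum_iA_{l_i}v_i$, with at most $w+n$ vectors
$v_i\in k_0[t]^n$. Write $a=\sum_ib_iv_i$ with $b_i\in A_{l_i}$. Then $z:=(a,b)$ has
transcendence degree $\le w+n$ over $k_0(t)$. A specialization $(a',b')$ near $z$ has
$a'=\sum_ib_i'v_i$ and $b_i'\in A_{l_i}$, so $a'\in\Lambda$.

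\smallskip
To 2): Let $\Gamma\subset A^2$ be the graph of $\theta$. The map
$(f,g)\mapsto g-\theta(f)$ identifies $(\Gamma+t\Gamma)/\Gamma$ with the image of
$t\theta-\theta t$. Further, $\Gamma$ is spanned by vectors in $k_0[t]^2$ if and only
if all $\theta(t^j)$ lie in $k_0[t]$. Now apply 1).

\smallskip
To 3): For the two maps in question, $t\theta-\theta t$ is $f\mapsto-f$, respectively
$f\mapsto(t-h)\cdot(f\circ h)$. Both have infinite rank.

Let $B\ne k$ be a subalgebra of $A$ of finite width. Then $B$ is infinite dimensional,
so there is a nonzero $b\in B$ with $tb\in B$. Thus $A\subseteq\Frac B$. Since $A$ is
a finite $B$-module, $B$ contains a nonzero ideal $qA$. So $B$ has finite codimension.
It is also Diophantine, being the sum of $qA$ and a finite dimensional space. It
remains to note that $B$ has finite width if it has finite codimension, and also,
by~1), if it is Diophantine.

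\smallskip
To 4): Clearly $\rk(D_m)\le m$. The nonzero terms $t^ix_i^{m+1}$ have degrees which
are distinct modulo $m+1$, so there is no cancellation of leading terms. It follows
that $t^m\notin D_m$. It also follows that for $d:=(m+1)(m-1)+m-1$, the set
$D_m\cap A_d$ is the image of the $k$-points under
\[
\mu:A_{m-1}^m\to A_d,\qquad x\mapsto\sum_{i=0}^{m-1}t^ix_i^{m+1}.
\]
Let $Z_0$ be the closure of the image of $\mu$. Suppose that $D_m$ is defined with $e$
unknowns over a relatively algebraically closed $k_0$ of finite transcendence degree.
Take $x\in A_{m-1}^m$ with coefficients algebraically independent over $k_0$. Then the
$k_0$-locus of $a:=\mu(x)$ is $Z_0$, and Theorem~\ref{width},~1) forces $Z=Z_0$.

For general $x$, the tangent space $T$ of $Z_0$ at $\mu(x)$ is the image of $d\mu$.
So $T$ is spanned by the polynomials $t^{i+j}x_i^m$ with $0\le i,j\le m-1$, and $T+tT$
is spanned by those with $0\le i\le m-1$, $0\le j\le m$. For $x_i=t^i$ the latter are
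the distinct monomials $t^{i(m+1)+j}$, so they are linearly independent for general
$x$ as well. Thus $\wdt(T)=m$, and Theorem~\ref{width},~2) with $n=1$ gives $m\le e$.
The last assertion follows, because a fiber of a Diophantine set $D$ has rank at most
$\rk(D)$.

\smallskip
To 5): The condition is necessary, as in \cite{GPP}: bounding the degree of the
witness exhibits the set as a union of semialgebraic sets over the field of
definition. Conversely, let $a$ lie in a set $X\subseteq D$ which is semialgebraic
over $k_0$. We may suppose that $X$ is given by equations and strict inequalities over
$k_0$. Let $b$ be the tuple of coefficients of $a$. Every specialization $(a',b')$ of
$(a,b)$ has $b'$ as the coefficient tuple of $a'$, provided $b'$ is constant, and $b'$
satisfies the same equations over $k_0$ as $b$. So $a'\in X$ for the specializations
near $(a,b)$, and Theorem~\ref{main},~ii) holds with $\rho=n(d+1)$. \qed

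\begin{remark}\label{sharp}
Let $k\subset\RR$ be real closed of transcendence degree $r<\infty$, and suppose that
$k$ contains the real numbers occurring in a fixed Diophantine definition of $\QQ[t]$
in $\RR[t]$. By Tarski's theorem, the formulas of Lemma~\ref{eval} define evaluation
over $k[t]$ too. Every finite subset of $k$ lies in a ring
$\ZZ[x_1,\dots,x_{r+2}]\subset k$: take a transcendence basis, a primitive element,
and the inverse of a common denominator. Hence $g=df/dt$ if and only if
$f=F_c(t,x)$ and $g=(\partial F_c/\partial T)(t,x)$ for some $c\in\NN$ and
$x\in k^{r+2}$. So differentiation \emph{is} Diophantine over $k[t]$.
\end{remark}

\section{Proof of Theorem~\ref{degree}}

In this section $k=\CC$. Fix a system of equations over $A$ in $N$ variables, and let
$V_d\subseteq A_d^N$ be the algebraic set of its solutions of degree $\le d$. The
theorem rests on the following analog for polynomial solutions of the dichotomy found
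by \textsc{Koll\'ar}~\cite{Ko2} for rational ones.

\begin{prop}\label{growth}
If $\dim V_d>N$, then $\dim V_{2d}>\dim V_d$.
\end{prop}

Let $M\subseteq V_d$ be an irreducible component of maximal dimension, and let $Y$,
$\tY$, $M^\circ$ be as in Construction~\ref{sweep}, with all $d_i=d$. We first find
polynomial curves in the fibers of $Y$. We then use them to give a solution a pole at
a general point, and finally we move that pole to infinity.

\subs{A}{Polynomial curves in the fibers}

This step is an affine form of Mori's bend-and-break. The rescaling which it uses is
familiar from the work of \textsc{Jelonek} and \textsc{Laso\'n}~\cite{JL} on
non-properness sets.

Let $z\in M(k)$ and $x\in k$. The affine algebraic set $\{z'\in M\mid z'(x)=z(x)\}$
has dimension $\ge\dim M-N>0$. So it has a $k((u))$-point $z'$ which is not a
$k[[u]]$-point. Write
\[
z'(x+s)=z(x)+\sum_{j=1}^dc_js^j,\qquad c_j\in k((u))^N,
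\]
and let $\nu:=\max_j\big(-\mathrm{ord}_u(c_j)/j\big)$, so that $\nu>0$. Substitute
$s=u^\nu w$ and then set $u=0$. Since $Y$ is closed, the result is a nonconstant
polynomial map of degree $\le d$ from the $w$-line to the fiber $Y_x$, which sends $0$
to $z(x)$.

For $1\le\delta\le d$ let $R_\delta$ be the reduced scheme of tuples
$(p,c_1,\dots,c_\delta)$, where $p\in Y$ lies over $\Af^1$, $c_j\in\Af^N$,
$c_\delta\ne0$, and $p+\sum_jc_jw^j\in Y$ for all $w$. Here the sum is taken in the
fiber of $\mathbb E$. The points $(x,z(x))$ are dense in $Y$, so some $R_\delta$
dominates $Y$. Applying generic smoothness to $R_\delta\to Y$, we get:

\begin{fact}\label{spray}
There are $\delta\le d$ and a dense open $Y^\circ\subseteq Y$ over $\Af^1$, above
which $\tY\to Y$ is an isomorphism, with the following property. For each
$p\in Y^\circ(k)$ there are $c_1,\dots,c_\delta\in(\widehat\clO_{Y,p})^N$, with
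$c_\delta(p)\neq0$, such that
\[
\Phi(\eta,w):=\eta+\sum_{j=1}^{\delta}c_j(\eta)\,w^j
\]
defines a morphism $\operatorname{Spec}\widehat\clO_{Y,p}\times\Af^1\to Y$ over $\PP^1$.
\end{fact}

\subs{B}{Creating a pole}

\begin{lem}\label{glue}
Let $z\in M^\circ(k)$ and $x\in k$ satisfy $p:=(x,z(x))\in Y^\circ$. Then there is a
tuple $g\in k[[\epsilon]][t]^N$ of degree $\le2d$ in $t$ such that $g/(t-x)^d$ solves
the equations, reduces to $z$ modulo $\epsilon$, and has a nonzero polar part at $x$.
\end{lem}

\begin{proof}
Let $\sigma$ be the lift of $z$, and put $E:=E_\sigma$, $s:=t-x$,
$U:=\PP^1\setminus\{x\}$, and $k_n:=k[\epsilon]/(\epsilon^{n+1})$. We construct
compatible deformations of $\sigma$, namely sections $\sigma_n$ of $\tY$ over
$U\otimes k_n$ and $\eta_n$ of $\tY$ over $k[[s]]\otimes k_n$, such that
\[
\sigma_n=\Phi(\eta_n,\epsilon/s)\quad\text{over }k((s))\otimes k_n .
\leqno{(\ddag)}
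\]
This makes sense because $k[[s]]\otimes k_n$ is a complete local ring, and both sides
of $(\ddag)$ reduce to $\sigma$ modulo $\epsilon$, hence are points of $Y^\circ$.

For $n=0$ take $\sigma$ itself. Given $\sigma_n$ and $\eta_n$, lift both to $k_{n+1}$
arbitrarily. This is possible since $U$ and $\operatorname{Spec}k[[s]]$ are affine and
$\tY\to\PP^1$ is smooth along $\sigma$. The two sides of $(\ddag)$ then differ by
$\epsilon^{n+1}$ times an element of $E\otimes k((s))$. Changing the lift of $\eta_n$
by $\epsilon^{n+1}\zeta$, with $\zeta\in E\otimes k[[s]]$, changes the right side by
$\epsilon^{n+1}\zeta$, because $\Phi(\eta,0)=\eta$. Since $H^1(\PP^1,E)=0$, we have
\[
E\otimes k((s))=\Gamma(U,E)+E\otimes k[[s]] .
\]
So the two lifts can be corrected to satisfy $(\ddag)$.

By $(\ddag)$, the image of $\sigma_n$ in $\mathbb E$ has a pole of order at most
$\delta\le d$ at $x$. Thus it equals $g_n/s^d$ with $g_n\in A_{2d}^N\otimes k_n$. Let
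$g$ be the limit of the $g_n$, and $\eta$ the limit of the $\eta_n$. Then $g/s^d$
solves the equations. Its coefficient of $s^{-\delta}$ is
$\epsilon^\delta c_\delta(\eta)|_{s=0}$, which is nonzero since $c_\delta(p)\ne0$.
\end{proof}

\subs{C}{Moving the pole to infinity}

\begin{proof}[Proof of Proposition~\ref{growth}]
Consider the closed algebraic set
\[
W:=\{\,(\tau,g)\in\Af^1\times A_{2d}^N\mid g/(1-\tau t)^d\text{ solves the equations}\,\}.
\]
Its fiber over $\tau=0$ is $V_{2d}$. The map $(\tau,z)\mapsto(\tau,(1-\tau t)^dz)$
embeds $\Af^1\times M$ as a closed irreducible subset $W_0\subseteq W$. Apply
Lemma~\ref{glue} with $x=1/\tau$. It shows that through a general point of $W_0$ there
passes a $k[[\epsilon]]$-point of $W$ which does not lie in $W_0$. Hence $W_0$ is not
an irreducible component of $W$, and it lies in a component $W_1$ with
$\dim W_1\ge\dim M+2$. The fiber of $W_1$ over $\tau=0$ is nonempty, because it
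contains $M$. By Krull's principal ideal theorem this fiber has dimension at least
$\dim M+1$.
\end{proof}

\subs{D}{End of the proof of Theorem~\ref{degree}}

Suppose that $\deg f=\deg g$ is defined by equations in $f$, $g$ and $y\in A^e$. Put
$g:=t^{e+1}$, and consider the resulting system in the $N:=e+1$ variables $(f,y)$.
The polynomials $f$ of degree $e+1$ form a variety of dimension $N+1$, and this
variety is the union of the images of the sets $V_d$. Since $\CC$ is uncountable,
$\dim V_d>N$ for some $d$. By Proposition~\ref{growth} it follows that
$\dim V_d\to\infty$. On the other hand, all the $V_d$ are mapped to the fixed space
$A_{e+1}$ by $(f,y)\mapsto f$. So the fibers of these maps have unbounded dimension,
and these fibers are families of witnesses for pairs $(f,t^{e+1})$. \qed

\end{document}
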